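\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\def\e{\varepsilon}
\def\R{\mathbb R}\def\C{\mathbb C}\def\T{\mathbb T}
\def\V{\mathbb V}\def\W{\mathbb W}
\def\cA{\mathcal A}\def\cT{\mathcal T}\def\cS{\mathcal S}
\def\cU{\mathcal U}\def\cQ{\mathcal Q}\def\cK{\mathcal K}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\osc}{osc}

\title{Failure of large deviations for stationary measures of smooth diffusions and of second grade fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract:}
The paths of a stochastic second grade fluid satisfy a small noise large deviation principle on bounded time intervals. We show that its stationary measures need not satisfy one. The obstruction is already present in finite dimensions: there is a dissipative $C^\infty$ vector field $b$ such that the stationary measures of $dX=b(X)dt+\sqrt\e\,dW$ concentrate, up to errors $e^{-c/\e}$, on two disjoint compact sets in turn. Thus the finiteness assumption of Freidlin and Wentzell cannot be removed in general. We prove that it can be removed in dimensions up to three. The example also gives a negative answer to Mather's question whether the quotient Aubry set of a $C^\infty$ Lagrangian is totally disconnected.

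\section{Introduction}

Let $\mathcal O\subset\R^2$ be a smooth, bounded, simply connected domain, and let $\alpha,\nu>0$. The velocity of a second grade fluid in $\mathcal O$ under a small random force solves
\begin{equation}\label{fluid}
d(u-\alpha\Delta u)+\big(-\nu\Delta u+\curl(u-\alpha\Delta u)\times u+\nabla\mathfrak P\big)dt=F(u)dt+\sqrt\e\,G(u)dW,
\end{equation}
with $\operatorname{div}u=0$ and $u|_{\partial\mathcal O}=0$. This problem was solved in \cite{RS}, and its mixing was studied in \cite{WZZ}. Zhai and Zhang \cite{ZZ} proved a large deviation principle (LDP) for its paths on bounded time intervals, for arbitrary Lipschitz coefficients vanishing at zero.

A main purpose of such a theorem is to describe the long time behaviour: which states carry the stationary measure as $\e\to0$, and how unlikely are the others? Freidlin and Wentzell \cite[Chapter 6]{FW} answered this for the diffusion
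\begin{equation}\label{sde}
dX=b(X)dt+\sqrt\e\,dW,\qquad X\in\R^D,
\end{equation}
assuming that the limit sets of $\dot X=b(X)$ lie in finitely many equivalence classes. The stationary LDPs for reaction--diffusion, wave and Navier--Stokes equations in \cite{So,CR,Ma1,BC,Ma2} also assume a simple noiseless dynamics. For a driven fluid such an assumption can rarely be checked. It is unnecessary for gradient systems and on the circle \cite{FG}, and Puhalskii \cite{Pu} works under local finiteness. The basic question is whether any assumption is needed.

We show that one is needed, even for \eqref{sde} with a $C^\infty$ dissipative drift (Theorem \ref{main}). The same then holds for \eqref{fluid}, in every domain and for all $\alpha,\nu$, with additive noise and a smooth Lipschitz force (Theorem \ref{thfluid}). We know of no earlier counterexample. Mere non-convergence of the measures is a weaker phenomenon. It occurs for Gibbs measures \cite{CH} and is compatible with an LDP.

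The question is tied to a problem in Lagrangian dynamics. The equivalence classes of Freidlin and Wentzell correspond to the points of the quotient Aubry set of the Lagrangian $\frac12|v-b(x)|^2$. We prove that the stationary LDP holds whenever this metric space has zero length, and hence for every smooth dissipative drift if $D\le3$ (Theorem \ref{positive}). Mather \cite{M2} constructed finitely differentiable Lagrangians whose quotient is an interval. He asked whether the quotient of a $C^\infty$ Lagrangian is always totally disconnected; see \cite{FFR}. This is true in low dimensions and in other special cases \cite{M1,Sor,FFR}. Our example shows that it is false in general (Theorem \ref{mather}).

The construction starts from a very rough closed curve, carrying a function which is flat on the curve but not constant, as in Whitney's example \cite{Wh}. The curve is built from nested helices, in the spirit of \cite{As}. A drift which attracts to it at a polynomial rate makes travel along it costly. A second, weak drift is switched on by the noise, and its destination depends on the size of the noise. These drifts are only finitely differentiable, and the main difficulty is to realize them in a smooth system. We let auxiliary variables compute them, by iterating one fixed map. Infinitely many computations must run at once in finitely many variables, a difficulty familiar from \cite{Ho}. So each computation is undone after use \cite{Be}, which returns the memory intact to the slower ones, as in catalytic computation \cite{Cat}. The computations are superposed by the conjugation method of Anosov and Katok \cite{AK}.

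Our dimension $D$ is about $2.6$ million, and we have not tried to reduce it. The force in our fluid example depends on the velocity, as is allowed in \cite{ZZ}. We do not settle the case of a fixed body force, or that of an analytic drift.

Section 2 collects notation and known results. Section 3 contains the hypotheses and two elementary lemmas. The theorems are stated and proved in Section 4.

\section{Preliminaries}

Probability measures $\mu_\e$ satisfy the \emph{LDP} with a lower semicontinuous rate function $I\ge0$ if
\[
\limsup_{\e\to0}\e\log\mu_\e(K)\le-\inf_KI,\qquad
\liminf_{\e\to0}\e\log\mu_\e(U)\ge-\inf_UI
\]
for all closed $K$ and open $U$. The rate function is \emph{good} if its level sets are compact. Every exponentially tight sequence on $\R^D$ has a subsequence which satisfies the LDP with a good rate function \cite[Lemmas 4.1.23 and 1.2.18]{DZ}.

For a smooth vector field $b$ on $\R^D$ or on a flat torus, set
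\[
S_T(\gamma)=\frac12\int_0^T|\dot\gamma-b(\gamma)|^2dt,\qquad
h_T(x,y)=\inf_{\gamma(0)=x,\ \gamma(T)=y}S_T(\gamma),\qquad h=\liminf_{T\to\infty}h_T .
\]
The \emph{Aubry set} $\cA=\{x:h(x,x)=0\}$ is closed and contains every recurrent point of $b$. The function $h(x,y)+h(y,x)$ is a continuous pseudometric on $\cA$. The associated metric space $\bar\cA$ is the \emph{quotient Aubry set}. On a torus these are Mather's objects for the Tonelli Lagrangian $\frac12|v-b(x)|^2$, whose critical value is zero. We write $\mathcal H^1$ for one-dimensional Hausdorff measure.

\begin{thm}[\cite{FFR}]\label{ffr}
For a $C^\infty$ Tonelli Lagrangian on a closed manifold of dimension at most three, $\mathcal H^1(\bar\cA)=0$.
\end{thm}

For the fluid we use the notation of \cite{ZZ}. The space $\V$ consists of the divergence free fields in $H^1_0(\mathcal O)^2$, and $\W=\V\cap H^3$. We write $((u,v))=(\nabla u,\nabla v)$, $\|u\|^2=((u,u))$ and $(u,v)_\V=(u,v)+\alpha((u,v))$. The operator $\widehat B$ given by $\langle\widehat B(u,v),f\rangle=(\curl(u-\alpha\Delta u)\times v,f)$ satisfies, for $u,v,f\in\W$,
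\begin{equation}\label{B}
\langle\widehat B(u,v),f\rangle=-\langle\widehat B(u,f),v\rangle,\qquad
|\langle\widehat B(v,v),f\rangle|\le C\|v\|_\V^2\|f\|_\W ;
\end{equation}
see \cite{RS,ZZ}. Finally, $\T=\R/2\pi\mathbb Z$, and $Vf$ is the derivative of a function $f$ along a vector field $V$.

\section{Hypotheses}

For \eqref{sde} we assume:

\smallskip\noindent\textbf{(B)} $b$ is $C^\infty$, its derivatives of every positive order are bounded, and $b(x)\cdot x\le C-c|x|^2$ with $c>0$.

\smallskip\noindent
Then \eqref{sde} has a unique stationary measure $\mu_\e$. There are also $\rho_0,c>0$ such that every path satisfies
\begin{equation}\label{bounded}
|\gamma(t)|\le\max\big(\rho_0,e^{-ct}|\gamma(0)|\big)+CS_t(\gamma)^{1/2}.
\end{equation}
So $\cA$ is compact, and paths of small action starting from $\cA$ stay in a fixed ball. Cut off $b$ outside a larger ball and regard it as a field on a large torus. This does not change small values of $h$ on $\cA$. Hence $\bar\cA$ is locally isometric to a subset of the quotient Aubry set on the torus.

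For \eqref{fluid} we assume:

\smallskip\noindent\textbf{(F)} $F:\V\to\V$ is $C^\infty$ with bounded derivatives, its range is contained in a finite dimensional space, and $F(0)=0$.

\smallskip\noindent\textbf{(G)} $W$ is a $D$-dimensional Brownian motion and $G\in\V^D$ is constant.

\smallskip\noindent
We do not impose the normalization $G(0)=0$ of \cite{ZZ}, since it makes the state of rest stationary. A solution is an adapted process, continuous in $\V$ and locally bounded in $\W$, which satisfies \eqref{fluid} tested against $\W$. A stationary measure is the marginal law of a stationary solution.

\begin{lem}\label{lyap}
Assume \textbf{(B)}. Let $g\in C^2$ have bounded first and second derivatives. Suppose that $b\cdot\nabla g$ is bounded above, and is at most $-c<0$ on $\{g\ge a\}$. Then there is $\gamma>0$ such that $\mu_\e(g\ge a+r)\le Ce^{-\gamma r/\e}$ for all $r\geq0$ and all small $\e$.
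\end{lem}
\begin{proof}
For small $\gamma$ and $\e$, the generator applied to $f=e^{\gamma(g-a)/\e}$ is at most $\gamma\e^{-1}(C-cf/2)$. Hence $\int f\,d\mu_\e\le2C/c$.
\end{proof}

The choice $g=(1+|x|^2)^{1/2}$ shows that $(\mu_\e)$ is exponentially tight. The \emph{defect} of a locally Lipschitz path $X$ is $\mathsf e(t)=2|\dot X(t)-b(X(t))|$. The factor $2$ allows for polar coordinates below.

\begin{lem}\label{interp}
Let $dX=b(X)dt+d\eta$ with $\eta$ continuous. Put $\xi_l=2(1+\Lip b)\osc_{[l,l+1]}\eta$. There is a locally Lipschitz path $\tilde X$, equal to $X$ at integer times, such that both its defect and $|\tilde X-X|$ are at most $\xi_l$ on $[l,l+1]$.
\end{lem}
\begin{proof}
Take $\tilde X=X-\eta+\bar\eta$, where $\bar\eta$ interpolates $\eta$ linearly between integers.
\end{proof}

\section{Large Deviations of Stationary Measures}

\subsection{Main Results}

\begin{thm}\label{main}
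There exist $D$, a field $b$ on $\R^D$ satisfying \textbf{(B)} and $b(0)=0$, disjoint compact sets $K_0,K_1$, a constant $c>0$ and a sequence $\e_j\to0$ such that
\begin{equation}\label{alt}
\mu_{\e_j}(K_i)\ge1-e^{-c/\e_j}\qquad\text{for all large }j\equiv i\pmod 2 .
\end{equation}
In particular, $(\mu_\e)$ does not satisfy the LDP with any rate function.
\end{thm}

The last assertion follows from \eqref{alt}. The upper bound along even $j$ would give $\inf_{K_0}I=0$. The lower bound for the open set $K_1^c\supset K_0$ would then contradict \eqref{alt} along odd $j$.

\begin{thm}\label{mather}
For the same field, $\bar\cA$ contains a connected set with more than one point. Consequently there is a $C^\infty$ Tonelli Lagrangian on a torus whose quotient Aubry set is not totally disconnected.
\end{thm}

\begin{thm}\label{thfluid}
For all $\mathcal O,\alpha,\nu$ there are coefficients satisfying \textbf{(F)} and \textbf{(G)} with the following properties. For each $\e\in(0,1)$, equation \eqref{fluid} has exactly one stationary measure. These measures satisfy \eqref{alt} for two disjoint compact subsets of $\W$. Hence they satisfy no LDP on $\V$ or on $\W$.
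\end{thm}

\begin{thm}\label{positive}
Assume \textbf{(B)} and $\mathcal H^1(\bar\cA)=0$. Then $(\mu_\e)$ satisfies the LDP with a good rate function. In particular, this holds for every field satisfying \textbf{(B)} if $D\le3$.
\end{thm}

\subsection{Proof of Theorem \ref{main}}

Fix $d=400$, then a large integer $\lambda$, and then a large integer $n_1$. Set
\[
R=\lambda^d,\qquad w=\lambda^{-10},\qquad n_0=0,\qquad n_{j+1}=n_j^4,\qquad m_j=6n_j\qquad(j\ge1).
\]
We call $n$ a \emph{level of stage $j$} if $n_j\le n<n_{j+1}$. The levels $m_j$ are called \emph{special}. Constants may depend on $\lambda$. They do not depend on the level or the stage. Until the end of the proof of Lemma \ref{recover}, they do not depend on $n_1$ either.

\subsubsection*{A rough curve}

Write $q=(\theta,z)\in\T\times\C^d$ and $z_*(\theta)=(\frac14e^{iR\theta},0,\dots,0)$. Consider the tubes $\cT_0=\{|z|\le1\}$ and $\cT_1=\{8|z-z_*(\theta)|\le1\}$, and the map
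\[
Z(\theta,z)=\big(\arg z_1;\ 8z_2,\dots,8z_d,\ 8z_1e^{-iR\theta}-2\big).
\]
It is an $R$-fold covering $\cT_1\to\cT_0$. Its inverse branches are given by
\begin{equation}\label{inverse}
R\theta=\theta'-\arg(2+z_d'),\qquad z_1=\tfrac18|2+z_d'|e^{i\theta'},\qquad z_{l+1}=\tfrac18z_l'\quad(l<d).
\end{equation}
They all have the same differential, and its norm is at most $1/2$.

Let $\cT_n=Z^{-n}\cT_0$. On $\cT_n$ write $Z^n=(\theta_n,z^{(n)})$ and $r_n=|z^{(n)}|$. The formula $r_{n+1}=8|z^{(n)}-z_*(\theta_n)|$ extends $r_{n+1}$ to all of $\cT_n$, where it is at most $10$. Put $\cS_n=\cT_n\cap\{r_n\le0.45\}$. Then
\begin{equation}\label{nested}
\cT_{n+1}\subset\cT_n\cap\{r_n\le3/8\}\subset\cS_n .
\end{equation}
Formula \eqref{inverse} defines a continuous map of the universal cover of $\cT_0$ into itself, and $\cT_n$ is the projection of its $n$-th image. So $\cT_n$ is connected and $\theta$ takes all values on it. The same is then true of the compact set $\cT_\infty=\bigcap_n\cT_n$.

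The map $Z$ expands much less than its degree suggests. Choose $f_1,f_2\in C_c^\infty(\C;\C)$ with $|f_1|\le1$, $f_1(v)=v/|v|$ for $\frac18\le|v|\le1$, and $f_2(v)=v$ for $|v|\le10$. On $\C\times\C^d$ define
\[
\hat Z(\zeta,z)=\Big(f_1(z_1);\ f_2(8z_2),\dots,f_2(8z_d),\ f_2\big(8f_2(z_1)\overline{f_1(\zeta)}^{\,R}-2\big)\Big).
\]
With $\zeta=e^{i\theta}$, this map agrees with $Z$ on $\cT_1$, and on $\cT_0$ its $z$-part has norm $r_1$. Each coordinate of $\hat Z$ depends on at most two coordinates. All partial derivatives are bounded by an absolute constant $C_0$, except that of the last coordinate in $\zeta$, which is at most $C_0R$. Under iteration, a chain of dependence $\zeta\to z_d\to\dots\to z_1\to\zeta$ uses this large derivative at most once in $d$ steps. So, if $\lambda\ge2C_0$,
\begin{equation}\label{lip}
\Lip(\hat Z^n)\le C(2C_0)^nR^{n/d+1}\le C\lambda^{2n}.
\end{equation}
This also bounds the derivatives of $\theta_n$, $z^{(n)}$ and $r_n$.

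Fix smooth cutoffs $\chi,\bar\chi$ with values in $[0,1]$. Let $\chi=1$ on $[0,0.7]$ and $\chi=0$ on $[0.8,\infty)$. Let $\bar\chi=0$ on $[0,0.5]$ and $\bar\chi=1$ on $[0.6,\infty)$. Define $s:\cT_0\to\T$ by
\[
s=\theta+\sum_{n\ge1}R^{-n}\,1_{\cT_n}\,\chi(r_n)\arg(2+z_d^{(n)}),
\]
and let $s_n$ be the $n$-th partial sum. By \eqref{inverse}, $\arg(2+z^{(n)}_d)=\theta_n-R\theta_{n-1}$, so the differentials telescope. By \eqref{lip}, $s\in C^1$ and
\begin{equation}\label{flat}
|s-s_n|\le R^{-n-1}\ \text{ on }\cT_0;\qquad ds_n=R^{-n}d\theta_n,\quad|\nabla s|\le C\lambda^{-398n}\ \text{ on }\cS_n .
\end{equation}

\subsubsection*{The drift to be simulated}

Consider the following fields, which have no $\theta$-component:
\[
Y_{-1}=-\bar\chi(r_0)\,z,\qquad Y_0=-\chi(r_0)\bar\chi(r_1)\,(z-z_*(\theta)).
\]
Let $Y_n$ be the pullback of $Y_0$ by $Z^n$, extended by zero outside $\cT_n$. It pushes $\cS_n$ towards $\cS_{n+1}$ and vanishes on $\cS_{n+1}$.

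A further variable $y\in\R$ will detect the noise. Put $p=(q,y)$, $y_0=y$ and $y_{n+1}=\tanh(2\lambda y_n)$. Then
\begin{equation}\label{yn}
\min(\lambda^n|y|,\tfrac12)\le|y_n|\le(2\lambda)^n|y| .
\end{equation}
Let $\psi:\R\to[0,1]$ be smooth, with $\psi(y)=0$ for $|y|\le\frac14$ and $\psi(y)=1$ for $|y|\ge\frac12$. Let $\theta_j^*=0$ for even $j$ and $\theta_j^*=\pi/2$ for odd $j$. Put $V_n=Y_n$ if $n$ is not special, and
\[
V_n=Y_n-n^5\,\psi(y_n)\sin(\theta-\theta_j^*)\,(Z^n)^*\big(\chi(r_0)\partial_\theta\big)\qquad\text{if }n=m_j .
\]
We would like $q$ to follow $\sum w^nV_n$. This series does not converge in $C^\infty$, but its terms can be computed by iteration.

\begin{lem}\label{iterate}
There are an integer $k$ and smooth maps $\iota:\{|z|,|y|\le2\}\to[-1,1]^k$, $\Theta:\R^k\to[-1,1]^k$ and $O_n:\T\times\R^k\to\R\times\C^d$, $n\ge1$, with the following properties.
\begin{itemize}
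\item[(a)] All derivatives of $\Theta$ are bounded, $\Lip(\Theta^n)\le C\lambda^{2n}$, and $\|O_n\|_{C^r}\le C_rn^5$.
\item[(b)] $V_n(p)=O_n(\theta,\Theta^n\iota p)$ for $q\in\cT_0$.
\item[(c)] Let $q\in\cS_{n+1}$, and let $|y_n|\le1/8$ if $n$ is special. Then $O_n(\theta,\cdot)$ vanishes within a fixed distance $c>0$ of $\Theta^n\iota p$.
\end{itemize}
\end{lem}
\begin{proof}
We use points $(\zeta,z,P,y)$, where $P$ is a real square matrix of size $2d+1$. Let $\Lambda$ be a smooth compactly supported map on matrices with $\Lambda(P)=P$ for $\|P\|\le1$. We may assume $\Lip\Lambda\le\lambda$. Let $A(\zeta,z)$ be a smooth compactly supported matrix with $\|A\|\le1$, which vanishes for $|z|\ge1$ and equals the differential of \eqref{inverse} for $|\zeta|=1$, $|z|\le0.8$. Set
\[
\iota p=(e^{i\theta},z,\mathrm{Id},y),\qquad
\Theta(\zeta,z,P,y)=\big(\hat Z(\zeta,z),\ \Lambda(P)A(\hat Z(\zeta,z)),\ \tanh(2\lambda y)\big).
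\]
Let $\hat Y_0$ be $Y_0$ with $e^{iR\theta}$ replaced by $f_1(\zeta)^R$, and put
\[
O_n(\theta;\zeta,z,P,y)=\Lambda(P)\big[\hat Y_0(\zeta,z)-n^5\psi(y)\sin(\theta-\theta_j^*)\chi(|z|)\partial_\theta\big],
\]
where the second term is present only if $n=m_j$.

Part (a) follows from \eqref{lip} and the triangular form of $\Theta$. If $q\in\cT_n$ and $r_n\le0.8$, the matrix part of $\Theta^n\iota p$ is $(DZ^n)^{-1}$, and (b) holds. If $q\in\cT_n$ and $r_n>0.8$, both sides of (b) vanish. If $q\in\cT_l\setminus\cT_{l+1}$ with $l<n$, the matrix part is zero from step $l+1$ on, and again both sides vanish. Part (c) follows from the margins $0.45<0.5$ and $1/8<1/4$. Finally, a dilation of $\R^k$ brings the ranges of $\iota$ and $\Theta$ into the unit cube.
\end{proof}

\subsubsection*{The smooth vector field}

\emph{The clock.} Let $\phi\in\T^2$ move with velocity $(1,\omega)$, where $\omega=\sum_{i\ge1}2^{-n_i}$. The phase of stage $j$ is $\phi_j=k_j\cdot\phi\in\T$, where
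\[
k_j=2^{n_{j-1}}\Big(-\sum_{1\le i<j}2^{-n_i},\ 1\Big)\in\mathbb Z^2 .
\]
It moves with speed $\omega_j=2^{n_{j-1}}\sum_{i\ge j}2^{-n_i}\in[2^{-n_j},2^{-n_j/2}]$.

\emph{The programs.} A \emph{register} is a variable $x=(x',x'')\in\R^k\times\R^k$. We define a field $\Gamma_j(\tau,p,x)$ on it, for $\tau\in\T$. Divide $[0,1]$ into $2n_{j+1}$ equal slots $J_0,J_0',J_1,J_1',\dots$, which carry the instructions
\[
J_0:\ x'\leftarrow\iota p,\qquad J_n':\ x''\leftarrow\Theta(x'),\qquad J_n\ (n\ge1):\ x'\leftarrow x'' .
\]
The instruction $v\leftarrow f$ means $dv/d\tau=\varrho(\tau)(f-v)$, with the other half of the register at rest. Here $\varrho\ge0$ is a rescaled fixed bump, supported in the middle half of the slot, with integral $n_{j+1}^2$. Thus $x'$ is close to $\Theta^n\iota p$ during $J_n'$.

Put $\Gamma_j(\tau)=-\Gamma_j(2-\tau)$ on $[1,2]$ and $\Gamma_j=0$ on $[2,2\pi]$. Let $\Psi_j(\tau,p)$ be the flow of $\Gamma_j$ from $0$ to $\tau$, with $p$ frozen. It is the identity for $\tau\in[2,2\pi]$, so it is smooth in $\tau\in\T$. It maps each cube $[-a,a]^{2k}$ with $a\ge1$ into itself.

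We use two registers, one for the odd stages and one for the even stages. In formulas about a register, all indices have its parity. Define diffeomorphisms depending on $(\phi,p)$ by
\[
H_1=H_2=\mathrm{id},\qquad H_{j+2}=H_j\circ\Psi_j(\phi_j,p).
\]
Stage $j$ works with the variable $x_j=(x_j',x_j'')=H_j^{-1}(x)$. For a level $n$ of stage $j$, let $\beta_n(\phi_j)\ge0$ be a rescaled fixed bump supported in $J_n'$, with mean $1$ on $\T$. Then $\beta_n\le Cn^4$. For $n<n_1$ put $\beta_n=1$.

\emph{Cleaning.} Let $a_j=1+2^{-j}$. For $j\ge-1$ choose a smooth odd function $\kappa_j$ with $v\kappa_j(v)\ge0$, such that $\kappa_j(v)=0$ for $|v|\le a_{j+1}$ and $\kappa_j(v)=v$ for $|v|\ge a_j$. We take its $r$-th derivative to be $O(2^{jr})$ for $r\geq1$, and apply it to vectors componentwise. Let $\vartheta\ge0$ be a bump on $\T$, supported in $[3,4]$, with integral $10$.

\emph{The system.} Consider
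\begin{align}
\dot\phi&=(1,\omega),\qquad \dot y=-y^{59},\label{eqy}\\
\dot q&=\sum_{-1\le n<n_1}w^nV_n(p)+\sum_{j\ge1}\ \sum_{n_j\le n<n_{j+1}}w^n\beta_n(\phi_j)\,O_n(\theta,x_j'),\label{eqq}\\
\dot x&=-\kappa_{j_0}(x)+\sum_{j\geq1}\omega_j\,(H_j)_*\big[\Gamma_j(\phi_j,p,\cdot)-\vartheta(\phi_j)\kappa_j\big](x).\label{eqx}
\end{align}
There is one equation \eqref{eqx} for each register, with $j_0=-1$ or $0$. We call the $n$-th term of \eqref{eqq} the \emph{output} of level $n$. We call the term of \eqref{eqx} containing $\kappa_j$ the \emph{cleaning term} of index $j$.

The system is smooth. Indeed, the $x$-derivative of $\Gamma_i$ is $O(n_{i+1}^3)$, and all its derivatives of order $r$ are at most $C_rn_{i+1}^{3+r}(1+|x|)$. The map $H_j$ involves only stages $i\le j-2$, for which $n_{i+1}^3\le n_j^{3/4}$. This is the reason for using two registers. By Gronwall's inequality and the chain rule, at the points corresponding to $|x|_\infty\le5$,
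\begin{equation}\label{H}
\text{the derivatives of order $\le r$ of }H_j^{\pm1}\text{ in }(\phi,p,x)\text{ are at most }\exp(C_rn_j^{4/5}).
\end{equation}
So the terms of stage $j$ in \eqref{eqq} and \eqref{eqx} have $C^r$ norm at most $2^{-n_j/2}\exp(C_rn_j^{4/5})$. The series converge in $C^\infty$. For large $n_1$, the stages from $j$ on contribute at most $2^{-n_j/3}$ to the field.

To obtain a field on $\R^D$, regard $\theta$ and the two components of $\phi$ as the arguments of $\zeta_0,\zeta_1,\zeta_2\in\C$. Give each $\zeta_i$ the radial drift $\zeta_i(1-|\zeta_i|^2)/(1+|\zeta_i|^2)$. Let
\[
\cU=\{\tfrac12\le|\zeta_i|\le2,\ |z|\le1,\ |y|\le1,\ |x|_\infty\le4\text{ for both registers}\}.
\]
Keep the radial drifts, the rotation of $\zeta_1,\zeta_2$, and the terms $w^{-1}Y_{-1}$ and $-\kappa_{j_0}$ on the whole space. Extend $y^{59}$ from $[-1,1]$ to a smooth, odd, increasing function which is linear at infinity. Multiply all other terms by a cutoff which equals $1$ on $\cU$ and is supported near $\cU$. This defines $b$. It satisfies \textbf{(B)}, and $b(0)=0$.

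The field $b$ points strictly inwards on every face of $\cU$. So there is $\mathsf e_*\in(0,1)$ such that paths with defect at most $\mathsf e_*$ cannot leave $\cU$. Moreover, for small $\e$,
\begin{equation}\label{U}
\mu_\e(\cU^c)\le e^{-c/\e}.
\end{equation}
To see this, apply Lemma \ref{lyap} to $(1+|v|^2)^{1/2}$, where $v$ is $z$, $y$ or a register coordinate. The thresholds for $|v|$ are $0.9$, $1/2$ and $3$. Each $|\zeta_i|$ is an autonomous diffusion. Its stationary density is proportional to $r\exp\big(\frac2\e\int_1^rv\frac{1-v^2}{1+v^2}dv\big)$, which concentrates exponentially at $r=1$.

\subsubsection*{Deterministic estimates}

The next lemma says that the computations are correct whatever the initial content of the registers.

\begin{lem}\label{simulate}
Let $n$ be a level of stage $j$, and consider a path in $\cU$.
\begin{itemize}
\item[(a)] If $\mathsf e\le\lambda^{-n}$ on an interval $J$ with $|J|\ge\lambda^n$, then $\int_J\beta_n\,dt\ge|J|/2$.
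\item[(b)] Let $|\dot p|+\mathsf e\le\delta$ on $[t-\lambda^n,t]$, where $\lambda^{-20n}\le\delta\le\lambda^{-n}$. If $\beta_n(\phi_j(t))\ne0$, then
\[
|x_j'(t)-\Theta^n\iota p(t)|\le\lambda^{3n}\delta .
\]
\end{itemize}
\end{lem}
\begin{proof}
If $\mathsf e\le\lambda^{-n_j}$, then $\dot\phi_j/\omega_j\in[0.9,1.1]$. A turn of $\phi_j$ then takes time at most $C2^{n_j}$, and (a) follows.

Let $|\dot p|+\mathsf e\le\delta\le\lambda^{-n_j}$. By the definition of $H_j$,
\[
\big((1,\omega)\cdot\nabla_\phi H_j\big)\circ H_j^{-1}=\sum_{i\le j-2}\omega_i(H_i)_*\Gamma_i .
\]
So the earlier programs disappear from the equation for $x_j$. Also, for $j\ge3$, we have $H_j=H_{j-2}$ whenever $\vartheta(\phi_{j-2})\ne0$. Hence, as long as the cleaning terms of index at most $j-4$ vanish,
\begin{equation}\label{xj}
\dot x_j=\omega_j\Gamma_j(\phi_j,p,x_j)-\omega_j\vartheta(\phi_j)\kappa_j(x_j)-\gamma_j(t)\kappa_{j-2}(x_j)+\mathcal E_j,\qquad\gamma_j\ge0 .
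\end{equation}
By \eqref{H}, $|\mathcal E_j|\le\exp(Cn_j^{4/5})(\delta+2^{-n_{j+2}/3})$. The integral of $|\mathcal E_j|+|\dot p|$ over two turns is therefore at most
\[
\sigma_j=3^{n_j}(\delta+2^{-n_{j+2}/3})\le2^{-j}/10 .
\]

We prove the following statement by induction.

\smallskip\noindent$(C_j)$ \emph{If $|\dot p|+\mathsf e\le\lambda^{-n_j}$ from time $0$ on, then from time $3^{n_j}$ on we have $|x_j|_\infty\le4$, and the cleaning terms of index at most $j-4$ vanish.}

\smallskip\noindent
This is trivial for $j=1,2$. Assume $(C_j)$. While $\phi_j$ crosses $[3,4]$ we have $\Gamma_j=0$, and each component of $x_j$ of modulus above $a_j$ is damped at rate at least $\omega_j\vartheta$. At the end of the crossing, $|x_j|_\infty\le a_j+\sigma_j$. From then until $\phi_j$ next reaches $1$, only $\mathcal E_j$ can increase $\max(|x_j|_\infty,1)$. Hence
\begin{equation}\label{forward}
|x_j|_\infty<a_{j-1}\quad\text{and}\quad\kappa_{j-2}(x_j)=0\qquad\text{while }\phi_j\in[0,1].
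\end{equation}

Now let $\delta\le\lambda^{-n_{j+2}}$, and start at the end of such a crossing. At that time $x_{j+2}=x_j$. As long as $|x_{j+2}|_\infty<a_{j-1}$, the point $x_j=\Psi_j(x_{j+2})$ obeys the same bound. So the cleaning term of index $j-2$ vanishes, and \eqref{xj} holds for $j+2$. In that equation the term with $\kappa_j$ points inwards, and the other terms are $O(2^{-n_{j+2}/3})$. During one turn of $\phi_j$ they move $x_{j+2}$ by less than $2^{-j}/10$. Since $a_{j-1}-a_j=2^{-j}$, the bound persists until the end of the next crossing. This proves $(C_{j+2})$.

In the situation of (b), the interval is long enough for $(C_j)$ and \eqref{forward} to apply to the current passage through $[0,1]$. There \eqref{xj} reads $\dot x_j=\omega_j\Gamma_j+\mathcal E_j$. By variation of constants, each instruction is executed with error at most
\[
C\big(\sigma_j+e^{-n_{j+1}^2/2}\big)\le C3^n\delta .
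\]
Here we used $n<n_{j+1}$ and $\delta\ge\lambda^{-20n}$. By Lemma \ref{iterate}(a), the accumulated error is at most $C\lambda^{2n}3^n\delta\le\lambda^{3n}\delta$.
\end{proof}

\begin{lem}\label{recover}
Let $n_1$ be large enough. Let $N\ge n_1$ and $0\le n\le N$, and suppose that every special level below $n$ is at most $N/6$. Consider a path in $\cU$ with $\mathsf e\le\lambda^{-20N}$ on $[0,T]$. Then on $[\lambda^{21N},T]$ we have $q\in\cS_n$ and, almost everywhere,
\begin{equation}\label{effective}
\Big|\dot q-\sum_{i\ge-1}w^i\beta_iV_i(p)\Big|\le\gamma\,\lambda^{-2n}w^n .
\end{equation}
The constant $\gamma$ tends to $0$ as $n_1\to\infty$.
\end{lem}
\begin{proof}
By \eqref{eqy}, from time $t_{-1}=\lambda^{20N}$ on we have $|y|^{59}\le2\lambda^{-20N}$ and $|\dot y|\le3\lambda^{-20N}$. By \eqref{yn}, $|y_m|\le1/8$ at every special level $m\le N/6$.

Set $\cS_{-1}=\cT_0$ and $t_n=t_{n-1}+\lambda^{2n}+50w^{-n}$. Then $t_n<\lambda^{21N}$. We show by induction that, from time $t_n$ on, $q\in\cS_n$ and the outputs of all levels below $n$ vanish. There is nothing to prove for $n=-1$.

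Assume the claim for $n-1$. After $t_{n-1}$ we have $|\dot p|+\mathsf e\le\delta:=C(n+1)^9w^n$, and $V_i(p)=0$ for $i<n-1$. After a further time $\lambda^{2n}$, Lemma \ref{simulate}(b) applies to the levels $i\ge n_1$ with $n-1\le i\le2n$. The levels below $n_1$ are exact. So the left side of \eqref{effective} is at most
\[
C\sum_{\max(n-1,n_1)\le i\le2n}i^9w^i\lambda^{3i}\delta\ +\ C\sum_{i>2n,\ i\ge n_1}i^9w^i\ +\ \lambda^{-20N}
\ \le\ C\lambda^{-2n}w^n\sum_{i\ge n_1}i^{18}\lambda^{-4i}.
\]
This proves \eqref{effective}.

Consider the set $\cS_{n-1}\cap\{r_n\ge0.4\}$. By \eqref{nested}, $V_i=0$ there for $i>n$. Next, $V_{n-1}=Y_{n-1}$ and $Y_{n-1}r_n=-\bar\chi(r_n)r_n$. The extra term in a special $V_n$ does not change $r_n$. At the points of this set which lie in $\cT_n$ we have $r_{n+1}\ge1.2$. Thus $V_nr_n\le-\chi(r_n)(r_n-\frac14)$. By \eqref{lip} and \eqref{effective}, for large $n_1$,
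\[
\dot r_n\le-w^n\big(\beta_{n-1}\bar\chi(r_n)r_n+0.15\,\beta_n\chi(r_n)-0.01\big)\qquad\text{whenever }r_n\ge0.4 .
\]
In this region $r_n$ grows by at most $0.01$ in time $\lambda^n$. On longer intervals Lemma \ref{simulate}(a) applies. So the first term brings $r_n$ from at most $10$ to at most $0.61$ within time $40w^{-n}$, and keeps it there. The second term then brings it to at most $0.41$ within time $10w^{-n}$, and keeps it there.

Thus $q\in\cS_n$ from $t_n$ on. If $n-1<n_1$, the output of level $n-1$ is then zero by definition. Otherwise it is zero by Lemmas \ref{iterate}(c) and \ref{simulate}(b), since $\lambda^{3n}\delta$ is small.
\end{proof}

We now fix $n_1$. Consider a path in $\cU$ with $\mathsf e\le\xi_l\le1$ on $[l,l+1]$. Let $\cQ_n$ be the set of times $t$ such that $\xi_l\le\lambda^{-120n}$ whenever $[l,l+1]$ meets $[t-\lambda^{126n},t]$. These sets decrease with $n$. The path is understood to be defined far enough into the past.

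\begin{cor}\label{variation}
For $M\in\mathbb N\cup\{\infty\}$ and $T>0$,
\[
\int_{[0,T]\setminus\cQ_M}|\dot s|\,dt\le C\sum_l\xi_l^2\,1_{\{\xi_l>\lambda^{-120M}\}},
\]
with $C$ independent of $M$ and $T$. On $\cQ_\infty=\bigcap_n\cQ_n$ we have $\dot s=0$.
\end{cor}
\begin{proof}
Lemma \ref{recover} with $N=6n$, together with \eqref{flat}, gives $|\dot s|\le C\lambda^{-398n}$ on $\cQ_n$. For $6n<n_1$ this is trivial. Let $\Sigma$ be the sum in the statement. For $n\le M$, at most $\lambda^{240n}\Sigma$ indices have $\xi_l>\lambda^{-120n}$. Hence $|[0,T]\setminus\cQ_n|\le2\lambda^{366n}\Sigma$. Now sum over the sets $\cQ_{n-1}\setminus\cQ_n$, noting that $\cQ_0$ contains all times.
\end{proof}

\subsubsection*{The stationary measure}

Let $j$ be large. Put
\[
m=m_j,\qquad\e=\e_j=\lambda^{-60m},\qquad L=\lambda^{58m},\qquad v_*=m^5w^mR^{-m}.
\]
The coordinate $y$ is an autonomous diffusion. The process $\hat y(t)=\lambda^my(Lt)$ solves $d\hat y=-\hat y^{59}dt+d\hat W$ while $|\hat y|\le\lambda^m$. Call a block $[iL,(i+1)L]$ \emph{active} if $|y|\ge2\lambda^{-m}$ throughout its second half. Given the past, each block is active with probability at least some $p_0>0$ independent of $j$. Indeed, by symmetry and comparison it suffices to start from $\hat y=0$. Then, with a fixed positive probability, $|\hat y|\le3$ on $[0,1]$ and $\hat y\ge2$ on $[\frac12,1]$.

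Let $T$ be the least multiple of $L$ with $p_0v_*T\ge120$. Then $\e^{-1}L\le T\le\lambda^{411m}$. Let $X$ be the stationary solution of \eqref{sde} on $[-T,T]$, and apply Lemma \ref{interp} with $\eta=\sqrt\e\,W$. Call $l$ \emph{loud} if $\xi_l>\lambda^{-20m}$. For a small constant $a\le\mathsf e_*^2$, let $\Omega_j$ be the event that
\begin{itemize}
\item[(i)] $X(-T)\in\cU$;
\item[(ii)] $\sum_{l\text{ loud}}\xi_l^2\le a$;
\item[(iii)] at least $p_0T/(2L)$ blocks in $[0,T]$ are active.
\end{itemize}
The $\xi_l$ are independent, and $\mathbb E\exp(2c\xi_l^2/\e)\le C$ for some $c>0$. Therefore
\[
\mathbb E\exp\Big(\frac c\e\sum_{l\text{ loud}}\xi_l^2\Big)\le\big(1+Ce^{-c\lambda^{20m}}\big)^{2T}\le2 .
\]
We use this for (ii), estimate \eqref{U} for (i), and Azuma's inequality for (iii). With a new $c>0$, we obtain
\begin{equation}\label{Omega}
\mathbb P(\Omega_j^c)\le e^{-c/\e}.
\end{equation}

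On $\Omega_j$ the path $\tilde X$ stays in $\cU$. We follow its coordinates. Let $\cQ=\cQ_{m/6}\cap[0,T]$. By Corollary \ref{variation}, the variation of $s$ on $[0,T]\setminus\cQ$ is at most $Ca$. There are at most $\lambda^{40m}$ loud indices. So $\cQ$ has at most $\lambda^{40m}+1$ components, and it contains all but at most $2\lambda^{40m}$ blocks.

On $\cQ$, Lemma \ref{recover} applies with $n=N=m$, because $6m_{j-1}\le m_j$. There $q\in\cS_m$ and $V_i=0$ for $i<m$. We have $Y_m\theta_m=0$. Since the inverse branches of $Z$ contract, $\sum_{i>m}w^i\beta_i|V_i\theta_m|\le Cm^4w^m$. Hence \eqref{lip}, \eqref{flat} and \eqref{effective} give
\[
\dot s_m=-v_*\beta_m\psi(y_m)\sin(\theta-\theta_j^*)+O(v_*/m)\qquad\text{on }\cQ .
\]
Replacing $s_m$ by $s$ costs at most $2R^{-m}$ on each component of $\cQ$. Also, $v_*T$ is bounded. So if $a$ is small and $j$ is large,
\begin{equation}\label{ode}
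s(t)=s(0)-\int_0^t\sin(\theta-\theta_j^*)\,d\ell+\mathcal R(t),\qquad\sup_{[0,T]}|\mathcal R|\le0.01,
\end{equation}
where $d\ell=v_*\beta_m\psi(y_m)1_\cQ\,dt\ge0$. On the second half of an active block in $\cQ$, the coordinate $y$ of $\tilde X$ has modulus at least $\lambda^{-m}$. There $\psi(y_m)=1$ by \eqref{yn}. By (iii) and Lemma \ref{simulate}(a),
\[
\ell([0,T])\ge v_*\Big(\frac{p_0T}{2L}-2\lambda^{40m}\Big)\frac L4\ge12 .
\]

Measure angles in $(-\pi,\pi]$. The angle $f=s-\mathcal R-\theta_j^*$ is within $0.02$ of $\theta-\theta_j^*$. By \eqref{ode}, $d|f|\le-\frac14d\ell$ whenever $0.3\le|f|\le\frac{5\pi}6+0.03$. Consequently, on $\Omega_j$,
\[
|\theta(0)-\theta_j^*|\le5\pi/6\quad\Longrightarrow\quad|\theta(T)-\theta_j^*|\le\pi/6 .
\]
At times $0$ and $T$ we have $\tilde X=X$, and $X$ has law $\mu_\e$. By \eqref{Omega},
\[
\mu_\e\big(|\theta-\theta_j^*|\le5\pi/6\big)\le\mu_\e\big(|\theta-\theta_j^*|\le\pi/6\big)+e^{-c/\e}.
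\]
Hence $\mu_\e(|\sin(\theta-\theta_j^*)|>\frac12)\le e^{-c/\e}$. Together with \eqref{U}, this proves \eqref{alt} for the disjoint compact sets
\[
K_0=\cU\cap\{|\sin\theta|\le\tfrac12\},\qquad K_1=\cU\cap\{|\cos\theta|\le\tfrac12\}.
\]
The proof of Theorem \ref{main} is complete.\qed

\subsection{Proof of Theorem \ref{mather}}

Let $\cK$ be the set where $q\in\cT_\infty$, $y=0$, $\phi=0$, $|\zeta_i|=1$, and both registers are zero. It is compact and connected. We claim that the orbit of a point of $\cK$ is
\[
p(t)=p,\qquad\phi(t)=t(1,\omega),\qquad x(t)=\lim_{j\to\infty}H_j(\phi(t),p)(0),\qquad t\in\R .
\]
We have $\Gamma_j(\tau)=0$ and $\Psi_j(\tau)=\mathrm{id}$ for $|\tau|\le1/(8n_{j+1})$. So on bounded time intervals the sequence defining $x(t)$ is eventually constant. Every $x_j(t)$ lies in the unit cube, so all cleaning terms vanish and \eqref{eqx} holds. Since $x_j=\Psi_j(x_{j+2})$, we have $|x_j'-\Theta^n\iota p|\le C\lambda^{2n}e^{-n^2}$ during $J_n'$. By Lemma \ref{iterate}(c), all outputs vanish. This proves the claim.

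At time $t=2\pi2^{n_J}$ we have $\phi=(0,2\pi\omega_{J+1})$. Moreover, $|\phi_j|\le C2^{2n_{i-1}-n_i}$ for every $j$, where $i=\max(j,J+1)$. So every $\Psi_j$ is the identity at this time, and $x=0$. Letting $J\to\infty$ shows that the points of $\cK$ are recurrent. Hence $\cK\subset\cA$.

Let $\gamma$ be a path of small action $S$ from $X\in\cK$ to $X'\in\cK$. Extend it by the past orbit of $X$ and the future orbit of $X'$, along which $s$ is constant. Apply Lemma \ref{interp} with $\dot\eta=\dot\gamma-b(\gamma)$. Then $\sum\xi_l^2\le CS$, so the resulting path stays in $\cU$. Corollary \ref{variation} with $M=\infty$ gives $|s(X)-s(X')|\le CS$.

Thus $h(X,X')=0$ implies $s(X)=s(X')$. But $s$ is not constant on $\cK$, since $\theta$ takes all values and $|s-\theta|\le1/R$. So the image of $\cK$ in $\bar\cA$ is connected and is not a point. The statement on the torus follows from the remark after \eqref{bounded}.\qed

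\subsection{Proof of Theorem \ref{thfluid}}

Choose $D$ disjoint discs in $\mathcal O$. In the $i$-th disc let $e_i$ be the skew gradient of a radial bump, normalized in $\V$. Let $\Pi$ be the $\V$-orthogonal projection onto the span $\mathbb X$ of the $e_i$. For $u\in\mathbb X$, the field $\curl(u-\alpha\Delta u)\times u$ is radial in each disc, and so it is a gradient. Thus $\widehat B(u,u)=0$ on $\mathbb X$.

Let $b$ be the field of Theorem \ref{main}. For constants $M,\rho>0$ put $X_i(u)=\rho^{-1}(u,e_i)_\V$ and
\[
F(u)=-\nu\Delta\Pi u+M\rho\sum_ib_i(X(u))(e_i-\alpha\Delta e_i),\qquad G_i=\sqrt M\rho\,(e_i-\alpha\Delta e_i).
\]
Then \textbf{(F)} and \textbf{(G)} hold. A process in $\mathbb X$ solves \eqref{fluid} exactly when $dX=Mb(X)dt+\sqrt{M\e}\,dW$, which is a time change of \eqref{sde}. It remains to show that every stationary solution lies in $\mathbb X$.

Let $u$ be a solution and $v=u-\Pi u$. By It\^o's formula,
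\[
d\|u\|_\V^2=\big(-2\nu((v,u))+2M\rho^2\,b(X)\cdot X+M\e\rho^2D\big)dt+d\mathcal N,
\]
where $\mathcal N$ is a local martingale with $d\langle\mathcal N\rangle\le4M\rho^2\|u\|_\V^2dt$. We have
\[
-2\nu((v,u))\le-\nu\|v\|^2+\nu\alpha^{-1}\rho^2|X|^2 .
\]
By \textbf{(B)}, we can fix $M$ so that the drift is at most $-c\|u\|_\V^2+C\rho^2$, with $c,C$ independent of $\rho$ and $\e\in(0,1)$. The strong law for martingales then gives
\[
\limsup_{t\to\infty}\frac1t\int_0^t\|u\|_\V^2\,dt'\le C\rho^2\qquad\text{a.s.}
\]
The equation for $v$ contains no noise. By \eqref{B} and $\widehat B(\Pi u,\Pi u)=0$, we have $\langle\widehat B(u,u),v\rangle=-\langle\widehat B(v,v),\Pi u\rangle$. Hence
\[
\frac d{dt}\|v\|_\V^2\le-2\nu\|v\|^2+C\|\Pi u\|_\W\|v\|_\V^2\le\big(-c+C\|u\|_\V\big)\|v\|_\V^2 .
\]
If $\rho$ is small, $v(t)\to0$ almost surely. For a stationary solution this forces $v=0$.\qed

\subsection{Proof of Theorem \ref{positive}}

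We identify the rate function by balancing probability fluxes, an idea also used in \cite{Pu}. First we note the following fact.

\smallskip\noindent$(*)$ \emph{Let $U\supset\cA$ be open, $K$ compact and $M<\infty$. There is an integer $T$ such that every path from $K$ with $S_T\le M$ lies in $U$ at one of the times $1,\dots,T$.}

\smallskip\noindent
Otherwise, by \eqref{bounded} and compactness, some bounded path of finite total action avoids $U$ at all positive integer times. A limit of its integer shifts is a bounded orbit with the same property. So the complement of $U$ contains a nonempty compact set invariant under the time one map. This set contains a recurrent point, which is impossible.

By exponential tightness, it suffices to show that all subsequential rate functions coincide. Let $I$ be one of them. By Schilder's theorem and the contraction principle, the stationary process on $[0,T]$ satisfies the LDP along the same subsequence, with good rate function $I(\gamma(0))+S_T(\gamma)$. Stationarity gives
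\begin{equation}\label{fixed}
I(y)=\min_x\big(I(x)+h_T(x,y)\big)\qquad\text{for all }T>0 .
\end{equation}
In particular $I$ is finite and continuous. The function $V=\inf_{T\in\mathbb N}h_T$ is also continuous, as one sees by modifying paths on their first and last unit intervals. Apply $(*)$ to the minimizers in \eqref{fixed} and shrink $U$. This gives
\begin{equation}\label{repr}
I(y)=\min_{x\in\cA}\big(I(x)+V(x,y)\big).
\end{equation}

Suppose that $\cA$ is the union of two disjoint nonempty compact sets $\cA_\pm$. We claim that
\begin{equation}\label{balance}
\min_{x\in\cA_-,\,y\in\cA_+}\big(I(x)+V(x,y)\big)=\min_{x\in\cA_+,\,y\in\cA_-}\big(I(x)+V(x,y)\big).
\end{equation}
Take disjoint bounded open neighbourhoods $U_\pm$ of $\cA_\pm$. Let $\tau$ be the first positive integer time at which the stationary process is in $U_-\cup U_+$. Passages in the two directions alternate, so
\[
\Phi_\e:=\mathbb P(X_0\in U_-,\,X_\tau\in U_+)=\mathbb P(X_0\in U_+,\,X_\tau\in U_-).
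\]
For positive integers $T,T'$ we therefore have
\[
\frac1{T'}\,\mathbb P(X_0\in U_+,X_{T'}\in U_-)\le\Phi_\e\le\sum_{l=1}^T\mathbb P(X_0\in U_-,X_l\in U_+)+\mathbb P(X_0\in U_-,\tau>T).
\]
By $(*)$, the last term has an arbitrarily large exponential rate if $T$ is large. Apply the lower bound on the left and the upper bound on the right. Then optimize in $T'$ and shrink $U_\pm$. This gives ``$\le$'' in \eqref{balance}, and symmetry gives equality.

Let $I_1,I_2$ be two subsequential rate functions and $f=I_1-I_2$. By \eqref{fixed}, $|f(x)-f(y)|\le h(x,y)+h(y,x)$. Since $\mathcal H^1(\bar\cA)=0$, the compact set $f(\cA)$ has Lebesgue measure zero. If it is not a point, it has a gap. Then $\cA$ splits as above, with $\max_{\cA_-}f<\min_{\cA_+}f$. Passing from $I_2$ to $I_1$ adds at most $\max_{\cA_-}f$ to the left side of \eqref{balance}, and at least $\min_{\cA_+}f$ to the right side. This is a contradiction.

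So $f$ is constant on $\cA$, and by \eqref{repr} it is constant everywhere. Both rate functions have minimum zero, so $I_1=I_2$. The case $D\le3$ follows from Theorem \ref{ffr} and the remark after \eqref{bounded}.\qed

\begin{thebibliography}{99}\small
\bibitem{AK} D. V. Anosov, A. B. Katok, New examples in smooth ergodic theory. Ergodic diffeomorphisms, \emph{Trans. Moscow Math. Soc.} 23 (1970).
\bibitem{As} P. Assouad, Plongements lipschitziens dans $\R^n$, \emph{Bull. Soc. Math. France} 111 (1983).
\bibitem{Be} C. H. Bennett, Logical reversibility of computation, \emph{IBM J. Res. Develop.} 17 (1973).
\bibitem{BC} Z. Brze\'zniak, S. Cerrai, Large deviations principle for the invariant measures of the 2D stochastic Navier--Stokes equations on a torus, \emph{J. Funct. Anal.} 273 (2017).
\bibitem{Cat} H. Buhrman, R. Cleve, M. Kouck\'y, B. Loff, F. Speelman, Computing with a full memory: catalytic space, \emph{Proc. STOC} (2014).
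\bibitem{CR} S. Cerrai, M. R\"ockner, Large deviations for invariant measures of stochastic reaction--diffusion systems with multiplicative noise and non-Lipschitz reaction term, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 41 (2005).
\bibitem{CH} J.-R. Chazottes, M. Hochman, On the zero-temperature limit of Gibbs states, \emph{Comm. Math. Phys.} 297 (2010).
\bibitem{DZ} A. Dembo, O. Zeitouni, \emph{Large Deviations Techniques and Applications}, 2nd ed., Springer, 1998.
\bibitem{FG} A. Faggionato, D. Gabrielli, A representation formula for large deviations rate functionals of invariant measures on the one dimensional torus, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 48 (2012).
\bibitem{FFR} A. Fathi, A. Figalli, L. Rifford, On the Hausdorff dimension of the Mather quotient, \emph{Comm. Pure Appl. Math.} 62 (2009).
\bibitem{FW} M. I. Freidlin, A. D. Wentzell, \emph{Random Perturbations of Dynamical Systems}, 3rd ed., Springer, 2012.
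\bibitem{Ho} P. K. Hooper, The undecidability of the Turing machine immortality problem, \emph{J. Symbolic Logic} 31 (1966).
\bibitem{Ma1} D. Martirosyan, Large deviations for stationary measures of stochastic nonlinear wave equations with smooth white noise, \emph{Comm. Pure Appl. Math.} 70 (2017).
\bibitem{Ma2} D. Martirosyan, Large deviations for invariant measures of the white-forced 2D Navier--Stokes equation, \emph{J. Evol. Equ.} 18 (2018).
\bibitem{M1} J. N. Mather, Total disconnectedness of the quotient Aubry set in low dimensions, \emph{Comm. Pure Appl. Math.} 56 (2003).
\bibitem{M2} J. N. Mather, Examples of Aubry sets, \emph{Ergodic Theory Dynam. Systems} 24 (2004).
\bibitem{Pu} A. A. Puhalskii, Large deviation limits of invariant measures, \emph{Stoch. Dyn.} 23 (2023).
\bibitem{RS} P. A. Razafimandimby, M. Sango, Strong solution for a stochastic model of two-dimensional second grade fluids: existence, uniqueness and asymptotic behavior, \emph{Nonlinear Anal.} 75 (2012).
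\bibitem{Sor} A. Sorrentino, On the total disconnectedness of the quotient Aubry set, \emph{Ergodic Theory Dynam. Systems} 28 (2008).
\bibitem{So} R. Sowers, Large deviations for the invariant measure of a reaction--diffusion equation with non-Gaussian perturbations, \emph{Probab. Theory Related Fields} 92 (1992).
\bibitem{WZZ} R. Wang, J. Zhai, T. Zhang, Exponential mixing for stochastic model of two-dimensional second grade fluids, arXiv:1505.03940.
\bibitem{Wh} H. Whitney, A function not constant on a connected set of critical points, \emph{Duke Math. J.} 1 (1935).
\bibitem{ZZ} J. Zhai, T. Zhang, Large deviations for stochastic models of two-dimensional second grade fluids, \emph{Appl. Math. Optim.} 75 (2017).
\end{thebibliography}

\end{document}
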